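\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\vt}{\mathbin{\bar\otimes}}

\begin{document}

\title[Groups Morita equivalent to the free group]
{Groups with the same unitary representation theory as the free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if a countable group has two elements all of whose relations
contain an eighth power, then its category of unitary representations is
equivalent to that of the free group $\F_2$. This applies to free Burnside
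groups of large odd exponent, to Olshanskii's Tarski monsters, and to every
group with a nonabelian free subgroup. In the first two cases the unitary
dual is also Borel isomorphic to that of $\F_2$.
\end{abstract}

\maketitle

\section{Background, notation and the main theorem}

In 1974 Rieffel \cite{Rie} called two C$^*$-algebras \emph{Morita equivalent}
if their categories of representations on Hilbert space are equivalent by
means of normal $*$-functors. This relation is much coarser than strong Morita
equivalence, and one may hope to determine its classes. Beer \cite{Beer}
treated the nuclear case, proving that any two separable nuclear
C$^*$-algebras which are not of type I are Morita equivalent. By Thoma's
theorem \cite{Thoma}, it follows that the countable amenable groups which are
not virtually abelian all have the same category of unitary representations.

At the other extreme is the free group $\F_2$, whose representation theory
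contains that of every countable group. The problem of deciding which groups
are equally complicated has been studied in two settings. Kruglyak and
Samoilenko call a group \emph{$*$-wild} if a homomorphism into the unitary
matrices over $C^*(\F_2)$ induces a full functor on representations. A periodic
group never has this property, when the matrices are of finite size (see
\cite[Chapter 3]{OS}). Thomas \cite{Thomas} calls a countable group
\emph{representation universal} if the unitary dual of every countable group
is Borel reducible to its dual, and he showed that $\F_2$ is such a group.
Recently Lupini \cite{Lup} proved that no amenable group is representation
universal.

Here we settle the question, in Rieffel's form, for a large class of
nonamenable groups. The class contains all nonamenable linear groups, and also
the classical counterexamples to von Neumann's problem. For the latter we
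settle it in Thomas' form too. For instance, a group all of whose nontrivial
proper subgroups have the same prime order can have the same representation
category and the same unitary dual as $\F_2$. To our knowledge no group without
nonabelian free subgroups was known to have either property.

Such a group has no useful subgroup to induce from. We induce instead from a
random subtree of its Cayley graph, whose paths spell no cubes. The edges
of the tree occur with probabilities $p_k$ satisfying
\[
\sum_k p_k^3<\infty \qquad\text{and}\qquad \sum_k p_k^2=\infty .
\]
The first condition makes cubes rare enough to be deleted. The second allows
us to recover the inducing representation by averaging.

We now fix our notation. Groups are countable and discrete, and their
representations are unitary. A representation is \emph{separable} if its
Hilbert space is. We write $W^*(G)$ for the enveloping von Neumann algebra of
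the full group C$^*$-algebra. Thus representations of $G$ are the same as
normal unital representations of $W^*(G)$. Two groups are \emph{Morita
equivalent} if their full C$^*$-algebras are Morita equivalent in the sense
above. This is so whenever $W^*(G_1)\vt B(\ell^2)\cong W^*(G_2)\vt B(\ell^2)$.

The \emph{dual} $\widehat G$ is the set of classes of irreducible
representations of $G$. A map between duals is called \emph{Borel} if it is
induced by a Borel map between the standard Borel spaces of irreducible
representations. A \emph{Borel reduction} is an injective Borel map, and a
\emph{Borel isomorphism} is a bijection which is Borel in both directions.

Words are formed from letters and their inverses, and are reduced unless we say
otherwise. A word is \emph{$m$-free} if it has no subword $u^m$ with $u$
nonempty. We say \emph{cube-free} for $3$-free.

\begin{definition}
A family $(t_k)$ of elements of a group $G$ is \emph{$m$-independent} if no
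nonempty $m$-free word in the $t_k$ equals $1$ in $G$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $G$ be a countable group which contains an $8$-independent pair. Then $G$
is Morita equivalent to $\F_2$. More precisely:
\begin{enumerate}
\item every von Neumann algebra with separable predual is isomorphic to
$\rho(G)'$ for some separable representation $\rho$ of $G$;
\item $W^*(G)\vt B(\ell^2)\cong W^*(\F_2)\vt B(\ell^2)$;
\item if in addition every nontrivial element of $G$ has abelian centralizer,
then $G$ is representation universal, and $\widehat G$ is Borel isomorphic to
$\widehat{\F_2}$.
\end{enumerate}
\end{theorem}

The hypothesis passes from a subgroup to the whole group. It also comes out of
the usual proofs that Burnside groups are infinite. For sufficiently large odd
$n$, every nonempty word which is trivial in the free Burnside group $B(m,n)$
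contains an eighth power, and indeed a power comparable with $n$ (see \cite{Ad},
\cite[\S 19]{Ol} and \cite{Cou}). The same holds for the two generators of
Olshanskii's Tarski monsters of sufficiently large prime exponent; this is how
they are shown to be infinite in \cite[\S\S 26--28]{Ol}. In both families
nontrivial elements have cyclic centralizers \cite{Ad,Ol}. Hence:

\begin{corollary}
The groups $B(m,n)$, for $m\ge2$ and sufficiently large odd $n$, and
Olshanskii's Tarski monsters of sufficiently large prime exponent, are Morita
equivalent to $\F_2$. Their duals are Borel isomorphic to $\widehat{\F_2}$.
\end{corollary}

A pair which generates a free group freely is $8$-independent. So (1) and (2)
hold for $SL_3(\Z)$, for example, and we obtain a classification for linear
groups.

\begin{corollary}\label{linear}
The countable linear groups which are not virtually abelian form exactly two
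Morita equivalence classes, the amenable ones and the nonamenable ones.
\end{corollary}

We make no assertion about nonamenable groups with no $8$-independent pair.

Several ingredients of the proof have precedents. Random forests serve as
substitutes for free subgroups in the work of Gaboriau and Lyons \cite{GL}, and
were applied to unitarizability by Epstein and Monod \cite{EM}. Probabilistic
avoidance of repetitions along paths appears in \cite{AGHR}. Our positive
definite functions are modifications of the Riesz products on free groups of
\cite{Boz}. Obtaining the projection onto a cyclic vector from normalized
averages is a familiar way to prove irreducibility on free groups; see
\cite{FP}.

\section{Some properties of cube-free words}

From now on $G$ contains an $8$-independent pair. The first three lemmas
produce a convenient sequence in $G$. The remaining ones concern the random
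tree.

\begin{lemma}\label{seq}
$G$ contains an infinite $6$-independent sequence.
\end{lemma}

\begin{proof}
Let $c$ be a letter, and let $v_k$ be $4$-free words not involving $c$. Suppose
that the reduced forms of the $v_k^{-1}v_l$, $k\ne l$, are nonempty, $4$-free,
and distinct for distinct ordered pairs $(k,l)$. We claim that for $m\ge3$ the
substitution $x_k\mapsto v_kcv_k^{-1}$ takes nonempty $m$-free words to
nonempty $(m+1)$-free words.

Write $w=x_{k_1}^{e_1}\cdots x_{k_d}^{e_d}$, with $k_i\ne k_{i+1}$ and
$e_i\neq0$. The reduced form of its image is the nonempty word
\[
v_{k_1}\,c^{e_1}\,(v_{k_1}^{-1}v_{k_2})\,c^{e_2}\cdots
(v_{k_{d-1}}^{-1}v_{k_d})\,c^{e_d}\,v_{k_d}^{-1}.
\]
Call the displayed factors syllables. Suppose that this word contains
$u^{m+1}$, while $w$ is $m$-free. Then $u$ contains both a letter $c^{\pm1}$
and a letter of the other kind. Write $u=yz$, cutting between two letters of
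different kinds, so that $u^{m+1}=y(zy)^mz$. Each of the $m$ copies of $zy$
consists of an even number of complete syllables, none of them the initial or
the final one. Group these into consecutive pairs. Each pair consists of some
$c^{e_i}$ and an adjacent bracket, and so determines $x_{k_i}^{e_i}$. Thus $w$
contains an $m$-th power. This proves the claim.

If $(a,b)$ is $8$-independent, apply the claim with $c=a$ and the three words
$1,b,b^3$. This gives a $7$-independent triple. Now let $c$ be one member of the
triple, and let $v_k$ be the prefix of length $2^k$ of the Thue--Morse word in
the other two. The Thue--Morse word is cube-free, and the exponent sum
$2^l-2^k$ of $v_k^{-1}v_l$ determines $(k,l)$. A second application of the
claim finishes the proof.
\end{proof}

\begin{lemma}\label{sparse}
There are a $6$-independent sequence $(s_k)$ in $G$ and a subgroup $C$ of $G$
with the following property. Given $a,a'\in G$, for all sufficiently large $k$
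and $l$:
\begin{enumerate}
\item[(a)] $as_k=s_ka'$ if and only if $a=a'\in C$;
\item[(b)] $as_k\ne s_l^{\pm1}a'$ if $k\ne l$;
\item[(c)] the truth of $as_k=s_k^{-1}a'$ does not depend on $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(t_k)$ be $6$-independent. After passing to a subsequence, for each
$a\in G$ the sequence $t_kat_k^{-1}$ is either eventually constant or
eventually outside every finite set. Let $C$ be the subgroup of elements of
the first kind. Let $B_1\subset B_2\subset\cdots$ be finite symmetric sets with
union $G$. Choose $i_1<j_1<i_2<j_2<\cdots$ and put $s_k=t_{i_k}^{-1}t_{j_k}$,
taking $j_k$ so large that $s_kas_k^{-1}\notin B_k$ for all
$a\in B_k\setminus C$. Each element of $C$ commutes with $s_k$ for large $k$,
so (a) holds.

When a word in the $s_k$ is written out in the $t_i$ there is no cancellation.
Each letter $t_i^{\pm1}$ determines the letter $s_k^{\pm1}$ from which it came,
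and whether it is the first or the second half of it. So a sixth power in the
longer word yields a sixth power in the original one, and $(s_k)$ is
$6$-independent. In particular the $s_k$ are distinct. Pass to a subsequence
such that $s_l\notin B_ls_k^{\pm1}B_l$ for $k<l$; this gives (b). A further
diagonal subsequence gives (c).
\end{proof}

We fix $(s_k)$ and $C$. Let $F$ be the free group on letters $x_1,x_2,\dots$,
and let $q:F\to G$ be the homomorphism with $q(x_k)=s_k$.

\begin{lemma}\label{inj}
If $v,w\in F$ are cube-free and $q(v^{-1}w)\in C$ or $q(vw^{-1})\in C$, then
$v=w$. In particular $q$ is injective on cube-free words.
\end{lemma}

\begin{proof}
Let $z$ be the reduced form of the product in question. It is a concatenation
of two cube-free words, so it is $6$-free. Suppose that it is nonempty. If
$x_k$ does not occur in $z$, then $zx_kz^{-1}x_k^{-1}$ is reduced and $6$-free.
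For large $k$ its image in $G$ is $1$, which is a contradiction.
\end{proof}

Next we choose the probabilities. We divide $\N$ into consecutive intervals
$I_1,I_2,\dots$ of lengths $n_1,n_2,\dots$, and put
\[
p_k=r_j=(8^jn_j)^{-1/3}\qquad(k\in I_j).
\]
Thus $2\sum_kp_k^3=2/7$. The $n_j$ are chosen recursively. Given
$n_1,\dots,n_{j-1}$, choose $\gamma_j\in(2,3)$ so close to $3$ that
$2\sum_{i<j}n_ir_i^{\gamma_j}\le1/2$. Then, with $r_0=1/2$, take $n_j$ so large
that
\[
r_j\le r_{j-1}^2\qquad\text{and}\qquad \kappa_j:=n_jr_j^{\gamma_j}\ge10j .
\]
Note that $n_jr_j^2\ge\kappa_j$. For a word
$w=x_{k_1}^{\pm1}\cdots x_{k_d}^{\pm1}$ put $p(w)=p_{k_1}\cdots p_{k_d}$. Then
\begin{equation}\label{cubes}
\sum_{|w|=d}p(w)^3\le2^{-d}.
\end{equation}
In particular, for $\delta>0$ only finitely many words have $p(w)\ge\delta$.

\begin{lemma}\label{weights}
Let $S$ be a set of words.
\begin{enumerate}
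\item If $|S|\le n_j^2$, then $\sum_{w\in S}p(w)\le2(n_jr_j)^2$.
\item If $|S|\le n_j$, and no word of $S$ has a letter with index in $I_j$, then
$\sum_{w\in S}p(w)\le n_jr_j\,(r_j+j^{-1/3})$.
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the subscript $j$ from $n,r,\gamma,\kappa$. Call a word \emph{early} if
all its indices lie in $I_1\cup\dots\cup I_{j-1}$. By the choice of $\gamma$,
the sum of $p(w)^\gamma$ over the early words is at most $2$. A word with an
index beyond $I_j$ has $p(w)\le r^2$.

(1) The words of $S$ with $p(w)\le r^2$ contribute at most $(nr)^2$. Any other
word is early, or has the form $ux_k^{\pm1}v$ with $u,v$ early and $k\in I_j$.
The sum of $p(w)^\gamma$ over such words is at most $2+8\kappa$. Also
$p(w)\le p(w)^\gamma r^{2-2\gamma}$ when $p(w)>r^2$, and
$r^{2-2\gamma}=(nr)^2/\kappa^2$. So these words contribute at most
$(2+8\kappa)\kappa^{-2}(nr)^2\le(nr)^2$.

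(2) The words which are not early contribute at most $nr^2$. By H\"older's
inequality the early ones contribute at most
$2^{1/\gamma}n^{1-1/\gamma}=nr(2/\kappa)^{1/\gamma}\le nr\,j^{-1/3}$.
\end{proof}

Consider the Cayley tree of $F$, on which $F$ acts by left translation. Declare
each edge $\{w,wx_k\}$ \emph{open} with probability $p_k$, independently. An
\emph{open cube} is a geodesic segment, all of whose edges are open, whose label
has the form $z^3$ with $z$ nonempty. An edge is \emph{retained} if it is open
and lies on no open cube. For a configuration $\omega$, let $K(\omega)$ be the
set of vertices joined to $1$ by retained edges. Every word in $K(\omega)$ is
cube-free, and
\begin{equation}\label{cluster}
K(w^{-1}\omega)=w^{-1}K(\omega)\qquad(w\in K(\omega)).
\end{equation}
Let $\varphi(w)$ be the probability that $w\in K(\omega)$. Then $\varphi(1)=1$
and $0\le\varphi(w)\le p(w)$, and $\varphi$ vanishes off the cube-free words.

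\begin{lemma}\label{mult}
For all $u,v\in F$ and $\epsilon=\pm1$ we have
$\varphi(ux_k^\epsilon v)/p_k\to\varphi(u)\varphi(v)$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Take $k$ so large that $x_k$ does not occur in $u$ or $v$, and let $e$ be the
edge from $u$ to $ux_k^\epsilon$. Let $\omega^0$ and $\omega^1$ be obtained
from $\omega$ by closing and by opening $e$. The quotient in the statement is
the probability that $ux_k^\epsilon v\in K(\omega^1)$.

Let $D$ be the event that $e$ lies on an open cube of $\omega^1$. Orient such a
cube so that $e$ is read as $x_k$. It is determined by the cyclic permutation
$x_ky$ of its period which begins at $e$, together with the position of $e$
among its $3(|y|+1)$ edges. Its other edges are all open with probability
$p_k^2p(y)^3$. By \eqref{cubes}, the probability of $D$ is at most
$3p_k^2\sum_{d\ge0}(d+1)2^{-d}=12p_k^2$.

Let $E_1$ be the event that the segment from $1$ to $u$ is retained in
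$\omega^0$. Let $E_2$ be the same event for the segment from $ux_k^\epsilon$ to
$ux_k^\epsilon v$. These events depend on edges on opposite sides of $e$, so
they are independent. Since $\omega=\omega^0$ with probability $1-p_k$, their
probabilities are within $p_k$ of $\varphi(u)$ and $\varphi(v)$. Outside $D$,
the configurations $\omega^0$ and $\omega^1$ have the same open cubes, so that
$ux_k^\epsilon v\in K(\omega^1)$ if and only if $E_1$ and $E_2$ occur. The
lemma follows.
\end{proof}

\begin{lemma}\label{pd}
Let $\tau$ be a representation of $F$ on $H$. Define $\Phi:G\to B(H)$ by
$\Phi(q(w))=\varphi(w)\tau(w)$ for cube-free $w$, and $\Phi=0$ elsewhere. Then
$\Phi$ is positive definite on $G$.
\end{lemma}

\begin{proof}
By Lemma \ref{inj}, $\Phi$ is well defined. Let $g_1,\dots,g_d\in G$ be
distinct, and let $\xi_1,\dots,\xi_d\in H$. Write $w_{ij}$ for the cube-free
word with image $g_i^{-1}g_j$, when there is one. Put
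\[
J_i(\omega)=\{j: g_i^{-1}g_j\in q(K(\omega))\},
\]
a set which contains $i$. If $j\in J_i(\omega)$, then \eqref{cluster} gives
$J_j(w_{ij}^{-1}\omega)=J_i(\omega)$, and $w_{ij}^{-1}w_{ik}=w_{jk}$ for all
$k\in J_i(\omega)$. Thus the measure preserving map
$\omega\mapsto w_{ij}^{-1}\omega$ carries the event $\{j\in J_i\}$ onto
$\{i\in J_j\}$, and
\[
\sum_i\E\Big[\frac{1_{\{j,k\in J_i\}}}{|J_i|}\Big]
=\sum_i\E\Big[\frac{1_{\{i,k\in J_j\}}}{|J_j|}\Big]
=\E\big[1_{\{k\in J_j\}}\big].
\]
The right side is $\varphi(w_{jk})$ if $w_{jk}$ exists, and is $0$ otherwise.
Therefore
\[
\sum_{j,k}\langle\Phi(g_j^{-1}g_k)\xi_k,\xi_j\rangle
=\sum_i\E\Big[\frac1{|J_i|}\Big\|\sum_{j\in J_i}\tau(w_{ij})\xi_j\Big\|^2\Big]
\ge0 . \qedhere
\]
\end{proof}

\section{The case of abelian centralizers}

In this section we attach a representation of $G$ to each representation of an
arbitrary countable group, and we describe its commutant. The description is
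valid for every $G$ as above. It is exact when $C$ is trivial, and this will
give part (3) of the main theorem.

Let $\Lambda$ be a countable group, and fix a sequence $(y_j)$ in which every
element of $\Lambda$ occurs infinitely often. Let $\pi$ be a representation of
$\Lambda$ on a separable Hilbert space $H$. Put $M=\pi(\Lambda)''$ and
$b_j=\pi(y_j)$. With $\zeta=\sqrt{-1}$, define a representation $\tau$ of $F$ by
\[
\tau(x_k)=\zeta^kb_j\qquad(k\in I_j).
\]
Let $\Phi$ be as in Lemma \ref{pd}, and let $\rho=\rho_\pi$ be its minimal
Naimark dilation. Thus $\Phi(g)=V^*\rho(g)V$ for an isometry $V$, and the linear
span $\D$ of $\rho(G)VH$ is dense. In particular $\rho$ is separable.

By Lemma \ref{inj}, $\Phi(c)=0$ for $c\in C\setminus\{1\}$. So there is an
isometry $U$ on $\ell^2(C)\otimes H$ given by
$U(\delta_c\otimes\xi)=\rho(c)V\xi$. For $b\in B(H)$ put
$X(b)=U(1\otimes b)U^*$. Then
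\begin{equation}\label{X}
V^*\rho(h)^*X(b)\rho(g)V=\sum_{c\in C}\Phi(h^{-1}c)\,b\,\Phi(c^{-1}g)
\qquad(g,h\in G).
\end{equation}
By Lemma \ref{inj} again, this sum has at most one nonzero term. We shall
approximate $X(b_j)$ by the operators
\[
A_j=\frac1{n_jr_j}\sum_{k\in I_j}\zeta^{-k}\rho(s_k).
\]
Their norms need not be bounded, and the next lemma makes up for this.

\begin{lemma}\label{bound}
$\|A_j\rho(g)V\|^2\le3$ and $\|A_j^*\rho(g)V\|^2\le3$ for all $j$ and all
$g\in G$.
\end{lemma}

\begin{proof}
We have
\[
\|A_j\rho(g)V\|^2\le\frac1{(n_jr_j)^2}\sum_{k,l\in I_j}
\|\Phi(g^{-1}s_l^{-1}s_kg)\| .
\]
The terms with $k=l$ add up to $n_j\le(n_jr_j)^2$. The elements
$g^{-1}s_l^{-1}s_kg$ with $k\ne l$ are distinct, by Lemma \ref{inj}. So the
cube-free words which represent them are distinct too. By Lemma
\ref{weights}(1), these terms add up to at most $2(n_jr_j)^2$. For $A_j^*$ use
$s_ls_k^{-1}$ in place of $s_l^{-1}s_k$.
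\end{proof}

\begin{lemma}\label{limit}
$\|V^*\rho(h)^*(A_j-X(b_j))\rho(g)V\|\to0$ as $j\to\infty$, for all $g,h\in G$.
\end{lemma}

\begin{proof}
Let $w_k$ be the cube-free word with image $h^{-1}s_kg$, when there is one.
These words are distinct, and
\begin{equation}\label{sum}
V^*\rho(h)^*A_j\rho(g)V
=\frac1{n_jr_j}\sum_{k\in I_j}\zeta^{-k}\varphi(w_k)\tau(w_k),
\end{equation}
where we omit the $k$ for which $w_k$ does not exist. Fix $\delta>0$, and let
$P$ be the finite set of pairs of words $(u,v)$ with $p(u)p(v)\ge\delta$. Take
$j$ so large that all the indices occurring in these words precede $I_j$.

The $w_k$ with no index in $I_j$ contribute $o(1)$ to \eqref{sum}, by Lemma
\ref{weights}(2). Every other $w_k$ can be written as $ux_l^\epsilon v$, with
$l\in I_j$ and $\epsilon=\pm1$. If $(u,v)\notin P$ then
$\varphi(w_k)\le\delta r_j$, so these words contribute at most $\delta$ in norm.
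If $(u,v)\in P$ then the expression is unique. In that case the equation
$q(ux_l^\epsilon v)=h^{-1}s_kg$ reads
\[
as_k=s_l^\epsilon a',\qquad\text{where } a=(hq(u))^{-1},\quad a'=q(v)g^{-1}.
\]
For large $j$ this forces $l=k$, by Lemma \ref{sparse}(b). Conversely, if
$as_k=s_k^\epsilon a'$, then either $ux_k^\epsilon v=w_k$, or
$ux_k^\epsilon v$ is not cube-free and $\varphi$ vanishes on it. By Lemma
\ref{mult} it follows that \eqref{sum} is within $\delta+o(1)$ of
\[
\sum_{(u,v)\in P}\ \sum_{\epsilon=\pm1}
\Big(\frac1{n_j}\sum_{k\in I_j,\ as_k=s_k^\epsilon a'}\zeta^{(\epsilon-1)k}\Big)
\,\varphi(u)\varphi(v)\,\tau(u)\,b_j^\epsilon\,\tau(v).
\]

Suppose that $\epsilon=-1$. By Lemma \ref{sparse}(c), for large $j$ the inner
sum is either empty or equal to $\sum_{k\in I_j}(-1)^k$. So the bracket tends
to $0$. Suppose that $\epsilon=1$. By Lemma \ref{sparse}(a), for large $j$ the
bracket is $1$ if $q(u)=h^{-1}c$ and $q(v)=c^{-1}g$ for some $c\in C$, and is
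$0$ otherwise. For all small $\delta$, the set $P$ contains the pair which
corresponds to the nonzero term of \eqref{X}, if there is one. The terms with
$\epsilon=1$ then add up to $V^*\rho(h)^*X(b_j)\rho(g)V$. Let $j\to\infty$ and
then $\delta\to0$.
\end{proof}

\begin{theorem}\label{comm}
The map $T\mapsto U^*TU$ is an isomorphism of $\rho(G)'$ onto a von Neumann
algebra $Q$ with
\[
1\otimes M'\ \subset\ Q\ \subset\ B(\ell^2(C))\vt M' .
\]
\end{theorem}

\begin{proof}
Fix $y\in\Lambda$, put $b=\pi(y)$, and let $j\to\infty$ through the indices with
$y_j=y$. By Lemmas \ref{bound} and \ref{limit}, for $\xi,\eta\in\D$ we have
$A_j\xi\to X(b)\xi$ and $A_j^*\eta\to X(b)^*\eta$ weakly. If $T\in\rho(G)'$,
then $\langle A_j\xi,T^*\eta\rangle=\langle T\xi,A_j^*\eta\rangle$. In the limit
this gives $TX(b)=X(b)T$. Hence $X(b)\in\rho(G)''$.

In particular the projection $UU^*=X(1)$ lies in $\rho(G)''$. Its range contains
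$VH$, so its central support is $1$. Thus $R=U^*\rho(G)''U$ is a von Neumann
algebra, and $T\mapsto U^*TU$ is an isomorphism of $\rho(G)'$ onto $Q=R'$. The
algebra $R$ contains $U^*X(b)U=1\otimes b$ for each $b\in\pi(\Lambda)$. On the
other hand, the matrix entries $\Phi(c^{-1}gc')$ of $U^*\rho(g)U$ lie in $M$.
Therefore $1\otimes M\subset R\subset B(\ell^2(C))\vt M$. Now take commutants.
\end{proof}

We can now prove part (3) of Theorem \ref{main}. Suppose that nontrivial
elements of $G$ have abelian centralizers. An element of $C$ commutes with all
but finitely many $s_k$, and no two of these commute, by $6$-independence. So
$C=\{1\}$, and Theorem \ref{comm} says that
\[
\rho_\pi(G)'\cong\pi(\Lambda)' .
\]
Thus $\rho_\pi$ is irreducible if $\pi$ is. By uniqueness of minimal dilations,
$\rho_{\pi_1\oplus\pi_2}\cong\rho_{\pi_1}\oplus\rho_{\pi_2}$. Two irreducible
representations are equivalent exactly when their direct sum has a
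noncommutative commutant. Hence $\pi\mapsto\rho_\pi$ induces an injection of
$\widehat\Lambda$ into $\widehat G$.

For irreducible $\pi$, and a fixed unit vector $\xi\in H$, the representation
$\rho_\pi$ is the GNS representation of $g\mapsto\langle\Phi(g)\xi,\xi\rangle$.
This function depends continuously on $\pi$ for the topologies of pointwise
convergence, and the GNS construction is Borel. So our injection is a Borel
reduction, and $G$ is representation universal. The same argument applies with
$\F_2$ in place of $G$, so each of $\widehat G$ and $\widehat{\F_2}$ is Borel
reducible to the other. Two duals with this property are Borel isomorphic, by
the Cantor--Bernstein theorem of Motto Ros \cite{MR}; see \cite[\S 2]{Lup} for
this form of it and for the Borel GNS construction.

\section{End of the proof of the main theorem}

In general $C$ is not trivial; for instance it contains the center of $G$. We
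remove its effect by disintegrating. Write $L^\infty=L^\infty[0,1]$ and
$L^2=L^2[0,1]$. We use the following facts, in which all Hilbert spaces are
separable.

\begin{enumerate}
\item[(F1)] Let $N$ be a von Neumann algebra with center $Z$, let $\B$ be a type
I factor, and let $Q$ be a von Neumann algebra with
$1\otimes N\subset Q\subset\B\vt N$. Then $Q$ is generated by $1\otimes N$ and
$Q\cap(\B\vt Z)$. For a factor $N$ this is the splitting theorem of Ge and
Kadison \cite{GK}. The general case follows by decomposing over $Z$.
\item[(F2)] Let $\rho=\int^\oplus\rho_t\,dt$ be the decomposition of a
representation of $G$ over a subalgebra $\A_1\cong L^\infty$ of $\rho(G)'$. Then
$\rho(G)'\cap\A_1'=\int^\oplus\rho_t(G)'\,dt$. If there is an isomorphism of
this algebra onto $L^\infty\vt N$ which carries $\A_1$ onto
$L^\infty\otimes1$, then $\rho_t(G)'\cong N$ for almost every $t$
\cite[Part II]{Dix2}.
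\item[(F3)] If moreover $\A_1\subset\rho(G)''$, then the $\rho_t$ are pairwise
disjoint for $t$ outside a null set \cite[8.4.1]{Dix1}.
\item[(F4)] Two faithful normal unital representations of a von Neumann algebra
become unitarily equivalent after tensoring with the identity on $\ell^2$.
\end{enumerate}

The next lemma is part (1) of Theorem \ref{main}.

\begin{lemma}\label{all}
Every von Neumann algebra $N$ on a separable Hilbert space $L$ is isomorphic to
the commutant of a separable representation of $G$.
\end{lemma}

\begin{proof}
The algebra $M=L^\infty\vt N'$ on $H=L^2\otimes L$ is generated by a countable
group $\Lambda$ of unitaries, and $M'=L^\infty\vt N$. Apply Theorem \ref{comm}
to the identity representation of $\Lambda$. Put $\B=B(\ell^2(C)\otimes L^2)$,
and let $Z$ be the center of $N$. We obtain a separable $\rho$ with
$\rho(G)'\cong Q$, where $1\otimes N\subset Q\subset\B\vt N$, and where the
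center of $Q$ contains $1\otimes L^\infty\vt Z$.

Let $\A$ be a maximal abelian $*$-subalgebra of $Q\cap(\B\vt Z)$, and put
$Q_1=Q\cap\A'$. Then $Q_1$ contains $1\otimes N$, and $Q_1\cap(\B\vt Z)=\A$. By
(F1), $Q_1$ is generated by $1\otimes N$ and $\A$.

Since $\A$ contains $1\otimes L^\infty\vt Z$, the conditional measures of $\A$
over $Z$ are nonatomic. By Rokhlin's structure theorem for measurable
partitions \cite{Rok}, there is an isomorphism $\theta:\A\to L^\infty\vt Z$
which is the identity on $Z$. Let $Z$ act as a maximal abelian algebra on its
standard space $L^2(Z)$. Then the inclusion $\A\subset\B\vt Z$ and the map
$\theta$ are faithful normal representations of $\A$, on
$\ell^2(C)\otimes L^2\otimes L^2(Z)$ and on $L^2\otimes L^2(Z)$. By (F4) their
amplifications are intertwined by a unitary. This unitary commutes with $Z$, so
it is a matrix with entries in $Z$. Letting those entries act on $L$ instead,
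we get a unitary which commutes with $N$. Conjugation by it shows that $\theta$
extends to an isomorphism of $Q_1$ onto $L^\infty\vt N$.

Put $\A_1=\theta^{-1}(L^\infty\otimes1)$. The algebra $\A$ is generated by
$\A_1$ and $1\otimes Z$, and the latter is central in $Q$. So $Q\cap\A_1'=Q_1$,
and the lemma follows from (F2).
\end{proof}

\begin{lemma}\label{summand}
For every countable group $\Lambda$, the algebra $W^*(\Lambda)\vt B(\ell^2)$ is
isomorphic to a direct summand of $W^*(G)\vt B(\ell^2)$.
\end{lemma}

\begin{proof}
Let $N$ have separable predual. By Lemma \ref{all}, some separable
representation of $G$ has commutant $L^\infty\vt N$. Decompose it over the
central subalgebra $L^\infty\otimes1$. By (F2) and (F3), we obtain continuum
many pairwise disjoint separable representations of $G$ with commutant $N$. Any
given separable representation of $G$ is disjoint from all but countably many
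of them, since they determine orthogonal projections on its Hilbert space.

Let $(\pi_i)$ be a maximal family of pairwise disjoint nonzero separable
representations of $\Lambda$. Then $W^*(\Lambda)\cong\bigoplus_i\pi_i(\Lambda)''$.
There are at most continuum many indices, so we may well order them in such a
way that each has fewer than continuum many predecessors. By the first
paragraph we can choose recursively pairwise disjoint separable representations
$\rho_i$ of $G$ with $\rho_i(G)'\cong\pi_i(\Lambda)'$. Applying (F4) to these
isomorphisms, and taking commutants, we get
\[
\rho_i(G)''\vt B(\ell^2)\cong\pi_i(\Lambda)''\vt B(\ell^2).
\]
Since the $\rho_i$ are pairwise disjoint, $\bigoplus_i\rho_i(G)''$ is a direct
summand of $W^*(G)$.
\end{proof}

Lemma \ref{summand} holds also with $\F_2$ in place of $G$. Thus each of
\[
W_1=W^*(G)\vt B(\ell^2)\qquad\text{and}\qquad W_2=W^*(\F_2)\vt B(\ell^2)
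\]
is isomorphic to a direct summand of the other. So there are central
projections $e\le f$ in $W_1$ with $W_2\cong fW_1$, and an isomorphism
$\alpha:W_1\to eW_1$. The central projections $\alpha^n(1-f)$, $n\ge0$, are
mutually orthogonal. Let $d$ be their sum, so that $\alpha(d)=d-(1-f)$. Then
\[
x\mapsto\alpha(xd)+x(1-d)
\]
is an isomorphism of $W_1$ onto $fW_1$. This proves part (2), and with it
Theorem \ref{main}.

\begin{proof}[Proof of Corollary \ref{linear}]
The amenable groups in question are mutually Morita equivalent, by the theorems
of Thoma and Beer quoted in \S 1. A nonamenable linear group has a finitely
generated nonamenable subgroup, so it contains $\F_2$ by the Tits alternative
\cite{Tits}. It is therefore Morita equivalent to $\F_2$. Finally, a Morita
equivalence preserves commutants of representations. These are all injective
for an amenable group, whereas the commutant of the regular representation of
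$\F_2$ is not injective. So the two classes are distinct.
\end{proof}

\end{document}
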